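\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\tO}{\widetilde O}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Pr}{\mathbb P}

\begin{document}
\title[Neighbourly surfaces in random hypergraphs]{Evolution of random hypergraphs: the hitting time for neighbourly surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $3$-uniform hypergraph on $n$ vertices is a neighbourly surface if it triangulates a closed surface and every pair of vertices lies in one of its triples. Such surfaces are to high-order connectivity what Hamilton cycles are to the connectivity of graphs. Under the necessary condition $n\equiv0,1\pmod 3$, we prove that with high probability the random $3$-uniform hypergraph process contains a neighbourly surface as soon as every pair lies in two triples. We deduce the limiting probability that $\cH^3(n,p)$ contains one. We also deduce that $K_n$ has $n^{(1/3+o(1))n^2}$ non-isomorphic triangular embeddings.
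\end{abstract}
\maketitle

\section{Evolution of random graphs}

Start with the vertex set $[n]=\{1,\dots,n\}$ and insert all possible edges one at a time, in uniformly random order. Several global properties of this process arrive at the very step that removes their last local obstruction. The first example is connectivity. (Limits are taken as $n\to\infty$, and \emph{whp} means with probability tending to one.)

\begin{theorem}[Bollob\'as and Thomason \cite{BT}]\label{t:conn}
Whp the random graph process becomes connected when its minimum degree reaches one.
\end{theorem}

Slightly later the process contains a spanning subgraph that is a closed one-dimensional manifold.

\begin{theorem}[Ajtai, Koml\'os and Szemer\'edi \cite{AKS}; Bollob\'as \cite{Bol}]\label{t:ham}
Whp the random graph process becomes Hamiltonian when its minimum degree reaches two.
\end{theorem}

Accordingly, for $p=(\log n+\log\log n+c)/n$ the binomial random graph $G(n,p)$ is Hamiltonian with probability tending to $e^{-e^{-c}}$ \cite{KS}.

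\section{Evolution of random hypergraphs -- Main results}

A $k$-uniform hypergraph is \emph{$j$-connected} if any two $j$-sets of vertices are joined by a sequence of edges in which consecutive edges share at least $j$ vertices. The process $\{\cH^k(n,M)\}_M$ inserts the $k$-subsets of $[n]$ in uniformly random order, and $\cH^k(n,p)$ contains each of them independently with probability $p$. Cooley, Kang and Koch \cite{CKK,CKK2} extended Theorem~\ref{t:conn} to this setting: whp the process becomes $j$-connected when every $j$-set is covered by an edge. We prove the corresponding extension of Theorem~\ref{t:ham} for $k=3$ and $j=2$, the setting of the random $2$-complexes of Linial and Meshulam \cite{LM}.

The \emph{degree} of a pair is the number of triples containing it. The \emph{link} of a vertex $v$ is the graph on $[n]\setminus\{v\}$ with an edge $xy$ for each triple $vxy$. A $3$-uniform hypergraph on $[n]$ is a \emph{neighbourly surface} if every link is a Hamilton cycle. Equivalently, its triples are the faces of a triangular embedding of $K_n$ in a closed surface. Such a hypergraph is $2$-connected and all its pairs have degree two. It has $n(n-1)/3$ triples, so $n\equiv0,1\pmod3$. That this condition suffices for $n\ge6$ is a central part of the Map Colour Theorem of Ringel and Youngs, proved by explicit constructions \cite{Rin}.

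The closest earlier results are the following. Luria and Tessler \cite{LT} found the sharp threshold, of order $n^{-1/2}$, for a $2$-sphere through all vertices; such a sphere contains only $3n-6$ pairs. Keevash \cite{Kee} and Jain and Pham \cite{JP}, building on \cite{KKKMO}, showed that the threshold for a Steiner triple system has order $\log n/n$; there the links are matchings, and no connectivity is required of them. R\"odl and Thomas \cite{RT} used the nibble to find nearly triangular embeddings of random graphs. Hitting times are known for hypergraph perfect matchings \cite{Kahn} and for $3$-uniform loose Hamilton cycles \cite{LL}. We know of no earlier threshold result for neighbourly surfaces.

Let $\tau_2$ be the first step of $\{\cH^3(n,M)\}_M$ at which every pair has degree at least two, and let $\tau_s$ be the first step at which it contains a neighbourly surface. Clearly $\tau_s\ge\tau_2$.

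\begin{theorem}\label{t:main}
Let $n\equiv0,1\pmod3$. Then whp $\tau_s=\tau_2$. Moreover, whp $\cH^3(n,\tau_2)$ contains a neighbourly surface that is non-orientable.
\end{theorem}

This determines the threshold in the binomial model, with the same limit law as for Hamilton cycles.

\begin{theorem}\label{t:law}
Let $n\equiv0,1\pmod3$ and $p=(2\log n+\log\log n+c_n)/n$. The probability that $\cH^3(n,p)$ contains a neighbourly surface tends to $0$ if $c_n\to-\infty$, to $e^{-e^{-c}}$ if $c_n\to c\in\mathbb R$, and to $1$ if $c_n\to\infty$.
\end{theorem}

The number of triangular embeddings of $K_n$ is at most $n^{(1/3+o(1))n^2}$. The lower bounds known to us have the form $2^{an^2}$ for certain residue classes \cite{BGGS}, and $n^{an^2}$, with a small constant $a$, for special infinite families of $n$ \cite{GG}. We obtain the correct exponent for all admissible $n$.

\begin{theorem}\label{t:count}
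For $n\equiv0,1\pmod3$, the graph $K_n$ has $n^{(1/3+o(1))n^2}$ non-isomorphic triangular embeddings. The same estimate holds for the non-orientable ones.
\end{theorem}

Our proof does not use the Map Colour Theorem. It does not produce orientable surfaces, and we make no claim for $k\ge4$.

\section{Proof outline and tools}

\subsection{Outline}
We must cover every pair exactly twice while keeping $n$ links connected. There are four steps.

First we fix a sparse \emph{template} of triples (Section~\ref{s:temp}). It can complete any suitable almost-surface, and then merge the cycles of each link without disturbing the other links.

The template is not contained in the random hypergraph. So we attach to each of its triples a \emph{booster}, which has two states and can stand in for that triple (Section~\ref{s:boost}). Boosters were introduced for designs by Delcourt, Kelly and Postle \cite{DKP}. Ours must in addition preserve the connectivity of every link.

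Next we cover the remaining pairs without ever closing a cycle in a link (Section~\ref{s:cover}). Almost all of them are covered by triples from a first round of exposure. Any other given triple is then used with probability only $o(1/n)$, so the Park--Pham theorem allows us to find these triples in a small second round.

Applying that theorem directly to the triples of the boosters would lose a constant factor in $p$. We therefore treat each booster as a single random element, and show separately that the random hypergraph contains an independent sample of boosters (Section~\ref{s:dom}).

\subsection{Tools}
Throughout, $n\equiv0,1\pmod3$ is large and
\[
\sigma=n^{-1/50},\qquad\delta=1/200 .
\]
The notation $\tO(\cdot)$ hides a fixed power of $\log n$. We write $\Delta(E)$ for the maximum degree of a graph $E$, and $\partial\cP$ for the simple graph of pairs covered by a family $\cP$ of triples. We use the inequalities of Chernoff and Harris, the bounded differences inequality, and the following standard bound. If the conditional probabilities of a sequence of events, each given the past, always sum to at most $\mu$, then
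\begin{equation}\label{e:tail}
\Pr(\text{at least $t$ of them occur})\le(e\mu/t)^t\qquad(t\ge\mu).
\end{equation}
In particular, if $\mu=\tO(\sigma)$ then only $O(1)$ of them occur, with probability $1-O(n^{-3})$.

A graph is \emph{divisible} if its degrees are even and its number of edges is a multiple of three. The next two results are special cases of the refined omni-absorber theorem and of the nibble with reserves.

\begin{theorem}[Delcourt and Postle \cite{DP2}]\label{t:omni}
There is a constant $C$ with the following property. Let $X$ be a graph on $[n]$ with $\Delta(X)\le n/C$. Then there is a graph $A$ on $[n]$, edge-disjoint from $X$, with $\Delta(A)\le C\max\{\Delta(X),\sqrt n\log n\}$, and there is a family $\cF_A$ of triangles of $X\cup A$, such that every edge lies in at most $C$ members of $\cF_A$, and $L\cup A$ decomposes into members of $\cF_A$ for every divisible $L\subset X$.
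\end{theorem}

\begin{theorem}[Delcourt and Postle \cite{DP1,DP2}]\label{t:nib}
There is $\alpha\in(0,1)$ such that the following holds for large $D$. Consider a $3$-uniform hypergraph on disjoint sets $V_1,V_2$ in which any two vertices lie in at most two edges. Call an edge a reserve edge if it has exactly one vertex in $V_1$. Suppose that every vertex of $V_1$ lies in between $D-D^{3/4}$ and $D$ edges inside $V_1$, and in at least $D^{1-\alpha}$ reserve edges. Suppose that every vertex of $V_2$ lies in at most $D$ reserve edges. Then some matching covers $V_1$.
\end{theorem}

\begin{theorem}[Haeupler, Saha and Srinivasan \cite{HSS}]\label{t:lll}
Consider finitely many bad events determined by independent variables. Suppose that each has probability at most $x/2$ and shares variables with at most $N$ others, where $(1-x)^N\ge1/2$. Then with positive probability none occurs. Conditioning on this multiplies the probability of any event $F$ by at most $(1-x)^{-N(F)}$, where $N(F)$ is the number of bad events sharing a variable with $F$.
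\end{theorem}

We need the spread theorem of \cite{FKNP,PP} in a weighted form.

\begin{lemma}\label{l:spread}
There is a constant $K_0$ with the following property. Let $\mathbf S$ be a random subset of a finite set $\Omega$ with $|\mathbf S|\le n^2$, and let $\kappa:\Omega\to(0,1]$ satisfy $\Pr(S\subset\mathbf S)\le\prod_{\omega\in S}\kappa(\omega)$ for all $S\subset\Omega$. Partition $\Omega$ into classes, each containing at most one element of $\mathbf S$ in every outcome. Independently draw at most one element from each class, so that each $\omega$ is drawn with probability at least $K_0\kappa(\omega)\log n$. Then whp the drawn elements contain a possible value of $\mathbf S$.
\end{lemma}

\begin{proof}
If $\kappa\equiv q$, then by \cite[Theorem 3]{Bell} a binomial random subset of density $48q\log_2(n^3)$ contains a possible value with probability at least $1-1/n$. In general, take $q\le\min\kappa$ very small. Replace each $\omega$ by $\lceil\kappa(\omega)/q\rceil$ copies, and replace each element of $\mathbf S$ by a random one of its copies. The uniform case then gives the conclusion when elements are drawn independently with probabilities $K_0\kappa(\omega)\log n$.

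Now change the sampling rule one class at a time, as in \cite{McD}. Given the other classes, either we have already succeeded, or we succeed exactly when an element of a certain subset of this class is drawn. By the union bound, the new rule makes this at least as likely.
\end{proof}

\section{Links and the template}\label{s:temp}

\subsection{Equivalence and wirings}
A \emph{partial system} is a multiset of triples in which every pair has degree at most two. We write $+$ for the union of multisets. A partial system is \emph{acyclic} if no link contains a cycle, where a repeated triple counts as a cycle of length two. Two acyclic partial systems are \emph{equivalent} if every pair has the same degree in both, and at every vertex the paths of the two links have the same pairs of endpoints. If part of a neighbourly surface is replaced by an equivalent system, every link remains a single cycle, so the result is again a neighbourly surface.

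Let $E$ be a graph, and for each vertex $w$ let $M_w$ be a matching on the neighbourhood $N_E(w)$. A \emph{wiring} consists of
\begin{itemize}
\item a \emph{cap} $xyz_{xy}$ for every edge $xy\in E$;
\item for every $w$ and every $ab\in M_w$, a \emph{fan} of some length $h\ge2$, that is, triples $wf_{i-1}f_i$ for $1\le i\le h$, with $f_0=z_{wa}$ and $f_h=z_{wb}$.
\end{itemize}
We require the new pairs $xz_{xy}$, $yz_{xy}$, $f_{i-1}f_i$ and $wf_i$ $(0<i<h)$ to be all distinct and outside $E$. In a wiring, the link of $w$ consists of vertex-disjoint paths. There is a path from $a$ to $b$ for each $ab\in M_w$, and a pendant edge at every other vertex of $N_E(w)$. All further paths avoid $N_E(w)$.

\subsection{The template}

\begin{lemma}\label{l:temp}
There are edge-disjoint graphs $X,A$ on $[n]$, a set $\cF$ of triples and an acyclic partial system $\cP_1\subset\cF$ with the following properties.
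\begin{enumerate}[(i)]
\item Any two vertices have at least $\sigma^2n/2$ common neighbours in $X$. Every edge of $X\cup A$ has degree one in $\cP_1$. Every pair has degree $O(1)$ in $\cF$. The graph $\Gamma:=\partial\cF$ equals $\partial\cP_1$, and $\Delta(\Gamma)=O(\sigma n)$.
\item Let $L\subset X$. Suppose that in $\cP_1+\cR$ the edges of $L\cup A$ have degree one and all other pairs have degree two. Suppose also that, for every $v$, each cycle in the link of $v$ contains an $X$-neighbour of $v$. Then $\cR+\cF^*$ is a neighbourly surface for some $\cF^*\subset\cF$.
\end{enumerate}
\end{lemma}

\begin{proof}
A typical outcome $X$ of $G(n,\sigma)$ has the required common neighbourhoods and $\Delta(X)\le2\sigma n$. Take $A$ and $\cF_A$ from Theorem~\ref{t:omni}.

We use the following greedy extension. Suppose we have a graph of maximum degree at most $D=o(n)$, and sets $S_1,S_2,\dots$ of between one and five vertices, with each vertex in at most $D$ of the sets. Then we can join each $S_i$ to a vertex $z_i\notin S_i$ by new, distinct edges, keeping the maximum degree $O(D)$. Indeed, choose the $z_i$ in turn, using no vertex more than $2D$ times. At most $n/2$ vertices are ever exhausted, and only $O(D)$ others are unavailable at any step.

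Let $v$ have neighbours $x_1,\dots,x_m$ in $X\cup A$. Five rounds of greedy extension give, for every $v$ and every $i\le m$, a copy of $K_6$ containing $v$. These copies are edge-disjoint from each other and from $X\cup A$. Delete a perfect matching from each to obtain an octahedron $O_{v,i}$. Colour its faces black and white so that each colour class decomposes its edges. Let $a_ib_ic_id_i$ be the link of $v$ in $O_{v,i}$, with $a_ib_i$ and $c_id_i$ black.

Let $E$ be the union of $X$, $A$ and the octahedra. Put the pairs $x_ia_i$ $(i\le m)$ and $b_ic_{i+1}$ $(i<m)$ into $M_v$. For each vertex $w\ne v$ of $O_{v,i}$, put into $M_w$ one diagonal of the $4$-cycle that is the link of $w$ in $O_{v,i}$. Two more rounds of greedy extension give a wiring with fans of length two. Let $\cP_1$ consist of this wiring and the black faces. Let $\cF$ consist of $\cP_1$, the white faces and $\cF_A$. The description of links in a wiring shows that $\cP_1$ is acyclic, and (i) follows.

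For (ii), note that $L\cup A$ is divisible, because $2K_n$ has even degrees and $3\mid n(n-1)$. The graph $A$ is divisible as well, hence so is $L$. Add a decomposition of $L\cup A$ from $\cF_A$. Now every link is $2$-regular. Every cycle in the link of $v$ contains some $x_i$, and hence the corresponding $a_i$.

To \emph{switch} $O_{v,i}$ is to replace its black faces by its white ones. Consider a vertex $w\ne v$ of $O_{v,i}$, with link $abcd$, black edges $ab,cd$ and $ac\in M_w$. Switching changes the path $b\,a\cdots c\,d$ into $b\,c\cdots a\,d$. So it does not change the vertex set of any cycle in the link of $w$.

For each $v$ and each $i$ in turn, switch $O_{v,i}$ if $a_ib_i$ and $c_id_i$ lie on different cycles of the link of $v$. This merges those two cycles. Afterwards $a_i,b_i,c_i$ lie on one cycle for every $i$, and $b_i$ is wired to $c_{i+1}$. Thus all the $a_i$ lie on one cycle, and the link of $v$ is a Hamilton cycle.
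\end{proof}

We fix such a template from now on.

\section{The first round of exposure}\label{s:first}

Give the triples independent uniform weights in $[0,1]$, and insert them in order of weight. Put
\[
p_1=\frac{(2-\delta)\log n}{n},\qquad d=np_1,\qquad p=\frac{\delta\log n}{4n}.
\]
Let $H_1$ and $H^+$ consist of the triples of weight at most $p_1$ and at most $3\log n/n$ respectively. By \cite{CKK}, whp some pair lies in no triple of weight at most $p_1+3p$. Hence whp all triples of weight at most $p_1+3p$ are present at time $\tau_2$.

Choose a constant $\gamma>0$ such that $\Pr(\mathrm{Bin}(n-10,p_1)\le\gamma\log n)\le n^{-2+2\delta}$. Call a pair \emph{low} if its degree in $H_1$ is less than $\gamma\log n$. Two distinct pairs are \emph{adjacent} if they lie in a common triple of $H_1$, and distances between pairs refer to this relation. Let $\Gamma^+$ be the graph of pairs within distance one of $\Gamma$.

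\begin{lemma}\label{l:first}
Whp the following hold.
\begin{enumerate}[(H1)]
\item Every pair has degree at least two and $O(\log n)$ in $H^+$. Every vertex lies in $(1+o(1))nd/2$ triples of $H_1$.
\item There are at most $n^{3\delta}$ low pairs. No triple of $H^+$ that contains a low pair contains an edge of $\Gamma$. Triples of $H^+$ that contain different low pairs are vertex-disjoint.
\item Every pair is within distance two of $O(1)$ edges of $\Gamma$, and $\Delta(\Gamma^+)=\tO(\sigma n)$.
\item Every pair is adjacent to $O(d^{2/3})$ pairs whose degree in $H_1$ is not $d\pm d^{2/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(H1) follows from standard binomial estimates. For (H2), the expected number of low pairs is at most $n^{2\delta}$. The expected number of low pairs that lie in $\Gamma$, or in a triple of $H^+$ with an edge of $\Gamma$, is $\tO(\sigma n^{2\delta})=o(1)$. The expected number of couples of low pairs that meet each other, or lie in intersecting triples of $H^+$, is $\tO(n^{4\delta-1})$. In these computations we disregard the boundedly many triples that are prescribed or shared, as the definition of $\gamma$ allows.

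For (H3), explore the pairs within distance two of a given pair. By (H1) we query the triples through $O(\log n)$ pairs. For each of these pairs, at most $2\Delta(\Gamma)$ triples through it contain another pair in $\Gamma$. So \eqref{e:tail} applies with $\mu=\tO(\sigma)$. Further, an edge $vx$ of $\Gamma^+\setminus\Gamma$ comes from a triple $vxy\in H_1$ with $vy\in\Gamma$ or $xy\in\Gamma$. For each $v$ there are $\tO(\sigma n)$ such triples, by Chernoff's inequality.

For (H4), reveal the triples $xyz_1,\dots,xyz_m$ of $H_1$ through a pair $xy$, where $m=O(\log n)$. With probability $1-O(n^{-3})$, these $m+2$ vertices span at most three further triples. If we count only triples whose third vertex is not among them, the degrees of the pairs $xz_i$ and $yz_i$ are independent binomial variables. Each deviates from $d$ by more than $d^{2/3}/2$ with probability $\exp(-\Omega(d^{1/3}))$. Apply \eqref{e:tail} with $t$ a large multiple of $d^{2/3}$.
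\end{proof}

Reveal $H_1$ and the weights of all triples containing a low pair. The conclusions of Lemma~\ref{l:first} concerning $H_1$ and the low pairs are now determined, and we assume that they hold. There are three independent copies $H_2,H_3,H_4$ of $\cH^3(n,p)$, independent of what has been revealed, in which every triple without a low pair has weight at most $p_1+3p$.

For each low pair take its two lightest triples. These are present at time $\tau_2$. Also take from $H_2$ a M\"obius band, consisting of five triples $\{v_i,v_{i+1},v_{i+2}\}$ with $i\in\mathbb Z_5$. We require it to avoid the vertices of the triples just chosen, and to contain no edge of $\Gamma$. Such a band exists whp by the second moment method: the expected number of bands tends to infinity, and every non-empty proper subset of a band has more vertices than triples. The expected number of bands containing an edge of $\Gamma$ is only $\tO(\sigma)$.

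Let $\cP_2$ consist of all the triples taken. It is acyclic, $\Delta(\partial\cP_2)\le4$, and $\partial\cP_2$ is disjoint from $\Gamma$. We regard $H_1$ and $\cP_2$ as fixed. It now suffices to show that whp there is a neighbourly surface $\mathcal S$ with
\begin{equation}\label{e:goal}
\cP_2\subset\mathcal S\subset\cP_2\cup H_1\cup H_3\cup H_4 .
\end{equation}
Indeed, no triple of $\mathcal S\setminus\cP_2$ can then contain a low pair, so $\mathcal S$ is present at time $\tau_2$. It is non-orientable because it contains a M\"obius band.

\section{Boosters}\label{s:boost}

\subsection{Construction}
Let $\ell$ be the least odd integer exceeding $10\log n/\log\log n$. A \emph{strand} $S(u,v;a,b)$ has \emph{apexes} $u,v$, \emph{ends} $w_0=a$, $w_\ell=b$, and inner vertices $w_1,\dots,w_{\ell-1}$. Its triples are
\[
uw_0w_1,\quad vw_1w_2,\quad uw_2w_3,\quad\dots,\quad uw_{\ell-1}w_\ell .
\]
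A fan of length $\ell$ is a strand with $u=v$. For $u\ne v$, the strands $S(u,v;a,b)$ and $S(v,u;a,b)$ on the same inner vertices cover the same pairs, except that the first covers $ua,ub$ and the second covers $va,vb$.

Take vertices $x_i$ and $y_i$ for $i\in\mathbb Z_6$, all distinct except that $y_1=y_4$. We call them the \emph{core}, and we call the cycle $x_1x_2\cdots x_6$ the \emph{hexagon}. Put $T=x_1x_3x_5$. Let $(a_i,b_i)=(x_{i-1},x_{i+1})$ for even $i$, and $(a_i,b_i)=(y_{i-1},y_{i+1})$ for odd $i$. With a separate set of new inner vertices for each $i$, define
\begin{align*}
\cD_1&=\{x_1x_2x_3,\ x_3x_4x_5,\ x_5x_6x_1\}+\textstyle\sum_iS(y_i,x_i;a_i,b_i),\\
\cD_0&=\{y_1y_2y_3,\ y_4y_5y_6\}+\textstyle\sum_iS(x_i,y_i;a_i,b_i).
\end{align*}
Then $\cD_1$ and $\cD_0+T$ are triangle decompositions of the same graph. Its edges inside the core are those of $T$, the pairs $x_ix_{i+1}$ and $y_iy_{i+1}$, and the pairs $x_iy_{i\pm1}$ with $i$ odd.

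\begin{lemma}\label{l:equiv}
The graph $\partial\cD_0$ has a wiring $\mathcal W$, on new vertices and with fans of length $\ell$, such that the systems $\cB_s:=\cD_s+\mathcal W$ have the following property: $\cB_0+T$ and $\cB_1$ are acyclic and equivalent.
\end{lemma}

\begin{proof}
Fix a vertex $w$. Its links in $\cD_1$ and $\cD_0+T$ are two perfect matchings on the same set. Suppose that $a,b$ are partners in neither matching. We may then put $ab$ into $M_w$, delete $a$ and $b$, and in each matching pair up their two former partners. This records the effect of wiring $a$ to $b$, and it closes no cycle in either link. As long as the matchings differ, their union contains an alternating cycle of length at least four, and we can choose $a,b$ at distance two on it. We continue until the matchings agree.

At the vertices of $T$ we must not use the edges of $T$. At $w=x_1$, begin with $ab=x_2x_6$. Then $x_3$ and $x_5$ are partners in both matchings, so they are never chosen. The vertices $x_3$ and $x_5$ are treated in the same way. The pendant edges and further paths of the wiring are the same in both systems.
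\end{proof}

We call $\cB_0$ and $\cB_1$ the two \emph{states} of the booster. The triples in strands, caps and fans are called \emph{fresh}. The pairs of $\partial\cB_0$ outside the hexagon are called \emph{far}. Each state has $O(\ell)$ strands, caps and fans, and hence $O(\ell^2)$ triples.

\subsection{Placing the boosters}
Put $J=\lceil16K_0\log n\rceil$. Let $T=x_1x_3x_5\in\cF$. No pair of $T$ is low. So by (H3), each pair of $T$ lies in at least $\gamma\log n-O(1)$ triples of $H_1$ whose other two pairs are outside $\Gamma\cup\partial\cP_2$. For the three pairs of $T$, choose three disjoint lists of $\lfloor\gamma\log n/4\rfloor$ third vertices of such triples. Running through these lists cyclically defines vertices $x_2,x_4,x_6$, and thus a hexagon, for every $j\in[J]$. By (H3):
\begin{equation}\label{e:hex}
\parbox{0.85\textwidth}{every hexagon lies in $\Gamma^+$; every pair lies in the hexagon of $O(1)$ choices of $(T,j)$; and every vertex does so for $\tO(\sigma n)$ choices.}
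\end{equation}

A \emph{placement} $\phi$ maps the remaining vertices of the booster to $[n]$. Define a distribution $\theta$ on placements as follows. Choose $y_1$ uniformly. Choose $(y_2,y_3)$ and $(y_5,y_6)$ independently and uniformly among the ordered edges of the link of $y_1$ in $H_1$. Choose all vertices outside the core independently and uniformly. We consider only placements with $\theta(\phi)>0$, so all triples that are not fresh lie in $H_1$.

By (H1), each vertex outside the hexagon takes any given value with probability $O(1/n)$. Each far pair disjoint from the hexagon takes any given value with probability $O(n^{-2})$. Together with \eqref{e:hex}, this has two consequences.
\begin{enumerate}[(P1)]
\item For fixed $(T,j)$, some far pair lies in a given graph $E$ with probability $\tO(\Delta(E)/n)$.
\item Summed over all $(T,j)$, the probability that a given pair is a far pair is $\tO(\sigma)$, and the probability that a given vertex is used is $\tO(\sigma n)$.
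\end{enumerate}
A placement is \emph{valid} for $(T,j)$ if all vertices of the booster are distinct and no far pair lies in $\Gamma^+\cup\partial\cP_2$. This has probability $1-\tO(\sigma)$.

\begin{lemma}\label{l:place}
There is a procedure that chooses, for each $T\in\cF$ in turn, an index $j_T$ and a valid placement $\phi_T$, and that fails with probability $o(1)$. Given the past, it chooses any $(j,\phi)$ with probability at most $2\theta(\phi)/J$. If it succeeds, the resulting systems $\cB_0(T)$ have the following properties. The system
\[
\cP:=\cP_1+\cP_2+\textstyle\sum_{T\in\cF}\cB_0(T)
\]
is an acyclic partial system, and its summands cover disjoint sets of pairs. Moreover, $\Delta(\partial\cP)=O(\sqrt\sigma n)$, and every pair is adjacent to $O(1)$ edges of $\partial\cP$.
\end{lemma}

\begin{proof}
Choose $j$ uniformly and $\phi$ from $\theta$. Condition on validity and on sharing no pair with an earlier system $\cB_0(T')$. Stop and fail if the earlier boosters have maximum degree above $\sqrt\sigma n$.

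The conditioning has probability $1-o(1)$. For far pairs this follows from (P1). Earlier far pairs avoid $\Gamma^+$, so they cannot lie in the hexagon. By (H3), only $O(1)$ earlier hexagons can share a pair with a hexagon of $T$, and they exclude $O(1)$ values of $j$. This proves the bound $2\theta(\phi)/J$. By (P2) and \eqref{e:tail}, whp all degrees remain $\tO(\sigma n)$, so we do not stop. Systems covering disjoint sets of pairs have vertex-disjoint link edges, so $\cP$ is acyclic.

Fix a pair $e$, and consider the $O(\log n)$ pairs adjacent to it. Only $O(1)$ of them lie in $\Gamma$, in $\partial\cP_2$ or in a chosen hexagon. By (P2) and \eqref{e:tail}, with probability $1-O(n^{-3})$ only $O(1)$ boosters have a far pair among them. Within one booster, expose the vertices outside the core one at a time, in order of construction. Each forms at most four pairs with earlier vertices, and under $\theta$ it creates a pair adjacent to $e$ with probability $\tO(1/n)$. So this happens more than ten times with probability $O(n^{-10})$. A union bound over all $e$ and $T$ gives the last assertion whp, and otherwise we declare failure.
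\end{proof}

\section{Boosters in the random hypergraph}\label{s:dom}

A \emph{slot} is a choice of $(T,s,j)\in\cF\times\{0,1\}\times[J]$. A \emph{candidate} is a slot together with a valid placement $\phi$ for $(T,j)$. For a candidate $B$ we put $\theta(B)=\theta(\phi)$, and we also write $B$ for the set of fresh triples of its state $\cB_s$.

\begin{lemma}\label{l:dom}
We can draw at most one candidate from each slot, independently for different slots, so that each $B$ is drawn with probability at least $\theta(B)/4$. This can be coupled with $H_3$ so that whp every drawn candidate is contained in $H_3$.
\end{lemma}

The proof adapts a coupling of Riordan \cite{Rio}. It rests on the following estimate.

\begin{lemma}\label{l:load}
Let $Z$ be a set of triples in which every pair has degree $O(1)$ and every vertex lies in $\tO(\sigma n)$ triples. Then, uniformly over candidates $B\subset Z$,
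\[
\sum_{t\in B}\ \sum_{B'\ni t}\theta(B')\,p^{-|B'\cap Z|}=o(1),
\]
where the inner sum is over candidates.
\end{lemma}

\begin{proof}
Let $C\ge1$ bound the pair degrees in $Z$, and put $\nu=C/(np)$. Then $\nu=\Theta(1/\log n)$, $\ell\nu=o(1)$ and $\nu^\ell=n^{-10+o(1)}$. Put
\[
g(x,y,z)=\frac1n+\frac{\one[xyz\in Z]}{np}.
\]
We build placements in four stages: the core, the six strands, the caps, and the fans. The \emph{mass} of a partial placement is its probability under $\theta$, multiplied by $ng(t)$ for every fresh triple $t$ placed so far. The \emph{load} of a pair or triple is the total mass, over all slots, of the injective partial placements in which it occurs. The inner sum in the lemma is at most the final load of $t$.

\smallskip\noindent\emph{Summing over a strand.}
Write the matrix $g(u,\cdot,\cdot)$ as $\Pi+N_u$, where all entries of $\Pi$ equal $1/n$. The matrix $N_u$ is symmetric, its row sums are at most $\nu$, and the sum of all its entries is $\tO(\sigma n)$. Let $P_i$ be a product of $i\le\ell$ matrices of the form $\Pi+N_u$, and let $W_i$ be the product of the corresponding matrices $N_u$. All row and column sums of $W_i$ are at most $\nu^i$.

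Expand $P_i$ into words, and consider a word containing $\Pi$. Each of its entries is at most $1/n$ times one factor for each maximal run of $N$'s. A run of length $h$ contributes $\nu^h$ if it begins or ends the word, and $\tO(\sigma)\nu^{h-1}$ otherwise. Summing over the positions and lengths of the runs gives
\begin{equation}\label{e:kernel}
P_i(a,x)\le\frac{(1-\nu)^{-2}(1+\tO(\sigma))^\ell}{n}+W_i(a,x)\le\frac{1+3\nu}{n}+W_i(a,x).
\end{equation}
Summing over the inner vertices of a strand or fan multiplies the mass by at most $nP_\ell(a,b)\le1+4\nu$. Summing over the new vertex of a cap multiplies it by at most $1+\nu$. So summing over any collection of these multiplies the mass by at most $(1+4\nu)^{O(\ell)}\le2$. In particular, a load at most doubles after the stage in which it arises.

\smallskip\noindent\emph{Light functions.}
Call a function $\omega\ge0$ on pairs \emph{light} if
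\[
\omega(e)=O\big(\one[e\in\Gamma^+]+\nu\one[e\in\partial Z]\big)+\tO(\sigma).
\]
In that case $\sum_y\omega(xy)=\tO(\sigma n)$ for every $x$. Call a function on triples \emph{light} if it is at most $g(t)\sum_{e\subset t}\omega(e)$ for some light $\omega$. Summing a light function on triples over the triples containing a pair gives a light function on pairs, because
\[
\sum_zg(x,y,z)\big(\omega(xy)+\omega(xz)+\omega(yz)\big)\le2\omega(xy)+\tO(\sigma)+O(\nu)\one[xy\in\partial Z].
\]
We show, stage by stage, that the loads of fresh triples and of the pairs of $\partial\cB_0$ are light. For pairs inside the core, this follows from \eqref{e:hex} and (P2).

Consider the stage of strands or the stage of fans. Let $\Lambda(u,v,a,b)$ be the total mass before this stage, counted once for each strand to be placed with apexes $\{u,v\}$ and ends $a,b$. The load arising when the $i$th triple has apex $u$ and $(w_{i-1},w_i)=(x,y)$ is at most
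\[
2g(u,x,y)\sum_{v,a,b}\Lambda(u,v,a,b)\,nP_{i-1}(a,x)P_{\ell-i}(y,b).
\]
(For $i=1$ and $i=\ell$, only strands whose first apex is $u$ are counted.) By \eqref{e:kernel},
\begin{equation}\label{e:split}
nP_{i-1}(a,x)P_{\ell-i}(y,b)\le\frac4n+n\nu^{\ell-1}+2W_{i-1}(a,x)+2W_{\ell-i}(y,b).
\end{equation}
We have $\sum_{v,a,b}\Lambda(u,v,a,b)=\tO(\sigma n)$, since the pairs joining a first apex to an end have light loads, and by (P2) for the second apexes of the six strands. So the first two terms of \eqref{e:split} contribute $\tO(\sigma)$, even after summing over $i$.

The last two terms are symmetric, so consider $W_{i-1}(a,x)$. For $i=1$ it contributes at most the earlier load of the pair $ux$, which is light. For $i\ge2$ it vanishes unless $vx\in\partial Z$, and its sum over $a$ is at most $\nu^{i-1}$. There are two cases.
\begin{itemize}
\item For the six strands, $\sum_b\Lambda(u,v,a,b)=O(1/n)$. Indeed, for a strand of even index, the vertices $u,v,a$ prescribe a hexagon edge and one vertex $y_h$. This leaves $O(1)$ slots, each with probability $O(1/n)$. For a strand of odd index, they prescribe one hexagon vertex and a pair $y_hy_{h\pm1}$. This leaves $\tO(\sigma n)$ slots, each with probability $O(n^{-2})$. Only $\tO(\sigma n)$ vertices $v$ have $vx\in\partial Z$, so the total contribution of all $i\ge2$ is $\tO(\sigma)$.
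\item For fans, $v=u$, and $\sum_b\Lambda(u,u,a,b)$ is bounded by the earlier load of $ua$, which is $O(1)$. The total contribution of all $i\ge2$ is $O(\nu)\one[ux\in\partial Z]$.
\end{itemize}
Thus the triples of the six strands have light loads, and hence so do all pairs of $\partial\cD_0$. A cap $t$ has load at most $2g(t)$ times the sum of the earlier loads of its pairs, which is light. Hence the pairs in caps have light loads, and the calculation above then applies to the fans.

Finally, $g(t)\le2\nu$ for every $t$. So the load of $t\in B$ is $O(\nu^2)$, unless $t$ contains an edge of $\Gamma^+$, in which case it is $O(\nu)$. As $B$ is valid, at most twelve of its $O(\ell^2)$ triples contain such an edge. The sum in the lemma is therefore $O(\nu+\ell^2\nu^2)=o(1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:dom}]
Put $\pi_B=\theta(B)p^{-|B|}$. Let $h$ be the number of strands and fans in $B$. Then $B$ has $|B|-h$ vertices outside the core and $|B|\ge h\ell$, so $\pi_B\le(n(np)^{-\ell})^h\le1$. Give each candidate an independent coin that shows heads with probability $\pi_B$. Let $E_B$ be the event that this coin shows heads and $B\subset H_3$.

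Go through the slots in order. In each slot, go through the candidates in order until one is drawn. On reaching $B$, let $q$ be the conditional probability of $E_B$ given the results of all earlier tests.
\begin{itemize}
\item If $q\ge\theta(B)/2$, test $E_B$ with probability $\theta(B)/(2q)$, and draw $B$ if it is tested and holds.
\item If $q<\theta(B)/2$, draw $B$ with probability $\theta(B)/2$ without a test. If it is drawn, say that the coupling has failed.
\end{itemize}
In both cases $B$ is drawn with conditional probability exactly $\theta(B)/2$. So the slots are independent, and each $B$ is drawn with probability between $\theta(B)/4$ and $\theta(B)/2$. Let $Z$ be the union of the drawn candidates. By \eqref{e:hex}, (P2) and \eqref{e:tail}, whp $Z$ satisfies the hypotheses of Lemma~\ref{l:load}. It remains to show that the coupling does not fail in that case.

Suppose that it fails at $B$, so that $B\subset Z$. Let $R\subset Z$ be the union of the candidates that have passed a test. Conditioning on the passed tests fixes some variables and leaves a product measure $\Pr'$. Let $\mathcal N$ be the set of candidates that failed a test and share a triple with $B\setminus R$. Let $F$ be the decreasing event that all the other failed tests fail. It is independent of $E_B$. By Harris's inequality,
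\begin{align*}
q&\ge\Pr'(E_B)\Big(1-\sum_{B'\in\mathcal N}\Pr'(E_{B'}\mid E_B\cap F)\Big)\\
&\ge\theta(B)\Big(1-\sum_{B'\in\mathcal N}\theta(B')p^{-|B'\cap(B\cup R)|}\Big).
\end{align*}
By Lemma~\ref{l:load} this is $(1-o(1))\theta(B)$, a contradiction.
\end{proof}

\section{Covering pairs without closing links}\label{s:cover}

We use an edge vortex, as in \cite{KKKMO}, and the local lemma distribution, as in \cite{JP}. The new point is a random labelling that keeps all links acyclic.

Regard every pair as having two \emph{copies}. Each triple of a partial system occupies one copy of each of its pairs. In an acyclic system, a \emph{segment} at $v$ is a component of the link of $v$, possibly a single vertex. It has two \emph{ends}, which are unoccupied copies of pairs containing $v$. Every unoccupied copy of $xy$ is an end of one segment at $x$ and of one segment at $y$.

A set of unoccupied copies is \emph{free} if it does not contain both ends of a segment. A \emph{clique} is a vertex set with one chosen copy of each of its pairs, and a \emph{triangle} is a clique on three vertices. An \emph{$S$-star} is a vertex $w\notin S$ with one chosen copy of $wx$ for each $x\in S$. A set $G$ of unoccupied copies is \emph{$(\rho,\xi)$-typical} if, for every vertex set $S$ of size $s\in\{1,2,3,4\}$, it contains at most $(1+\xi)\rho^sn$ $S$-stars, and at least $(1-\xi)\rho^sn$ free ones.

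\subsection{One step}

\begin{lemma}\label{l:step}
There is a constant $K$ with the following property. Let $r$ be an integer with $(\log\log n)^2\le r\le(\log n)^2$. Let $G$ be $(\rho,\xi)$-typical with respect to an acyclic system, where $\rho\ge\sigma^5$ and $\xi\le1/2$. Give the free triangles of $G$ weights $x_t\in[0,r^{-K}]$. Suppose that every copy in $G$ lies in at most $e^r$ triangles of positive weight, and that their total weight is $1\pm r^{-K}$.

Then there is a random set $\cM$ of copy-disjoint triangles of positive weight whose addition keeps the system acyclic. The set $G'$ of copies of $G$ left unoccupied satisfies the following.
\begin{enumerate}[(i)]
\item For every set $S$ of triangles and every set $F$ of copies,
\[
\Pr(S\subset\cM,\ F\subset G')\le\Big(\frac{1+r^{-2}}r\Big)^{|F|}\prod_{t\in S}r^Kx_t .
\]
\item With probability $1-O(n^{-3})$, the set $G'$ is $(\rho/r,\xi+O(r^{-2}))$-typical with respect to the enlarged system.
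\end{enumerate}
\end{lemma}

\begin{proof}
Put $m=r^6$. Independently give each segment a uniform \emph{class} $c\in[m]$ and a uniform \emph{layer} $i\in\mathbb Z_m$, and label its ends $(c,i,+)$ and $(c,i-1,-)$ in random order. So every copy has one label at each of its two vertices. It is \emph{blocked} if one of these labels has middle coordinate $0$. A triangle is \emph{admissible} if at each of its vertices its two copies have labels $(c,i,+)$ and $(c,i,-)$, for some $c$ and some $i\ne0$.

Adding copy-disjoint admissible triangles keeps the system acyclic. Indeed, along a cycle in a link the layer would increase by one from each segment to the next. The cycle would therefore use a junction with $i=0$. Note also that only segments of the same class are ever joined.

Independently mark each copy of $G$ as \emph{kept} with probability $1/r$, as \emph{optional} with probability $1/m$, and as \emph{required} with the remaining probability $\lambda$. With $\alpha$ from Theorem~\ref{t:nib}, put
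\[
b=\lceil15/\alpha\rceil,\qquad D_0=r^b,\qquad a=(1-1/m)(2m^2)^{-3},\qquad\beta=D_0/(a\lambda^2).
\]
Then $\beta=O(r^{b+36})$. We take $K$ large in terms of $b$. Independently \emph{sample} each triangle $t$ with probability $\beta x_t$.

For an unblocked copy $e$, consider the sampled admissible triangles containing $e$. Let $N_2(e)$, $N_0(e)$ and $N_1(e)$ count those whose other two copies are both required, both optional, and one of each, respectively. Call $e$ \emph{bad} if it is unblocked and one of the following fails:
\[
N_2(e)=D_0\pm D_0^{2/3},\qquad N_0(e)\ge r^{-12}D_0/2,\qquad N_1(e)\le D_0 .
\]
Condition on the labels of an unblocked $e$. A free triangle involves six distinct segments, so each one containing $e$ is admissible with probability exactly $a$. Hence the three counts have means $(1\pm r^{-K})$ times $D_0$, $D_0/(\lambda m)^2$ and $2D_0/(\lambda m)$.

First reveal the labels and marks. Each of these variables affects $O(1)$ triangles containing $e$, and each triangle involves $O(1)$ of them. So the total weight of the triangles of each of the three kinds has sum of squared differences $O(r^{-K})$. For large $K$, the bounded differences inequality shows that these weights are within a factor $1\pm D_0^{-1/3}/4$ of their means, with probability $1-O(e^{-r^3})$. Applying Chernoff's inequality to the sampling, we find that $e$ is bad with probability at most $e^{-r^2}$.

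Each bad event depends on $O(e^r)$ variables, and each variable affects $O(e^r)$ bad events. We apply Theorem~\ref{t:lll} with $x=2e^{-r^2}$ and condition on there being no bad copy. This multiplies the probability of an event depending on $h$ variables by at most $(1+e^{-r})^h$.

Let $V_1$ and $V_2$ be the sets of unblocked required copies and unblocked optional copies. Apply Theorem~\ref{t:nib}, with $D=\lceil D_0+D_0^{2/3}\rceil$, to the sampled admissible triangles that lie inside $V_1$ or have one copy in $V_1$ and two in $V_2$. Its hypotheses hold, since two copies lie in at most two triangles and $D^{1-\alpha}\le2r^{-15}D_0$. Let $\cM$ be the resulting matching. Then $G'$ contains every kept copy, and every copy in $G'$ is kept, optional or blocked.

The two ends of a segment cannot both have middle coordinate $0$. So before conditioning, all copies in $F$ are kept, optional or blocked with probability at most $(1/r+3/m)^{|F|}$. This event is independent of the sampling of $S$, and the two events depend on at most $3|F|+|S|$ variables. This proves (i).

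For (ii), fix $s$ vertices. A free star survives and remains free if its copies are kept and their segments at its centre have distinct classes. Before conditioning, this has probability at least $r^{-s}(1-6/m)$. Any star survives only if all its copies are kept, optional or blocked, which has probability at most $r^{-s}+12/m$. The numbers of stars with these two properties depend on $O(\rho^sn)$ variables, each with influence $O(1)$. They deviate from their means by more than $r^{-6}\rho^sn$ with probability $\exp(-\Omega(r^{-12}\rho^sn))$. The conditioning costs only a factor $\exp(O(e^{-r}\rho^sn))$. Since $\rho^sn\ge n^{3/5}$, a union bound proves (ii).
\end{proof}

The weights for all but the first step come from the following version of regularity boosting; see \cite{BGKLMO} for the method.

\begin{lemma}\label{l:frac}
Let $G$ be $(\rho,o(1))$-typical with $\rho\ge\sigma^5$. Then its free triangles have weights $x_t\in[0,2/(\rho^2n)]$ such that every copy in $G$ has total weight one.
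\end{lemma}

\begin{proof}
A free clique on $s\in\{2,3,4\}$ vertices extends to $(1+o(1))\rho^sn$ free cliques on $s+1$ vertices. Indeed, only $O(1)$ free stars contain the other end of a segment that ends in the clique. So a copy $e$ lies in $d_e=(1+o(1))\rho^2n$ free triangles and in $q_e=(1+o(1))\rho^9n^3/6$ free $5$-cliques. A free triangle lies in $(1+o(1))\rho^7n^2/2$ free $5$-cliques.

For a copy $e$ and a triangle $t$ in a $5$-clique $Q$, let $\psi(e,t)$ be $1/3$, $-1/6$ or $1/3$ according as they share two, one or no vertices. The sum of $\psi(e,t)$ over the triangles of $Q$ containing a copy $e'$ is $\one[e'=e]$. Hence the weights
\[
x_t=\frac1{\rho^2n}+\sum_{\substack{Q\supset t\\ Q\text{ free}}}\ \sum_{e\in Q}\frac{1-d_e/(\rho^2n)}{q_e}\,\psi(e,t)
\]
give every copy total weight one. The double sum is $o(1/(\rho^2n))$.
\end{proof}

\subsection{Iteration}

\begin{lemma}\label{l:cover}
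Fix a successful outcome $\cP$ of Lemma~\ref{l:place}. There is a procedure, failing with probability $o(1)$, that produces triples $\cM$ such that
\[
\cR=\cP_2+\textstyle\sum_T\cB_0(T)+\cM
\]
satisfies the hypotheses of Lemma~\ref{l:temp}(ii). Moreover, there is $\varepsilon=o(1)$, independent of $\cP$, such that every set $S$ of triples outside $H_1$ satisfies
\[
\Pr(\text{success and }S\subset\cM)\le(\varepsilon/n)^{|S|}.
\]
\end{lemma}

\begin{proof}
Let $G_0$ be the set of copies not occupied by $\cP$, except for those of the edges of $X\cup A$. By Lemma~\ref{l:place} it is $(2,o(1))$-typical. It contains no copy of a low pair. Put $r_*=\lceil(\log\log n)^2\rceil$ and
\[
r_0=r_*^{K+1},\qquad r_i=r_*+i\quad(i\ge1),\qquad\rho_0=2,\qquad\rho_{i+1}=\rho_i/r_i .
\]
Let $I$ be minimal with $\rho_I\le\sigma^5$. Then $I=O(\log n)$, and
\begin{equation}\label{e:sums}
\sum_{i\ge0}r_i^{-2}=o(1),\qquad\sum_{i\ge1}r_i^K\rho_i=O(1/r_*).
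\end{equation}
For $0\le i<I$ we apply Lemma~\ref{l:step} with $r=r_i$ to pass from $G_i$ to $G_{i+1}$, using the weights described below. We fail if conclusion (ii) does not hold. Thus every $G_i$ we reach is $(\rho_i,o(1))$-typical.

\smallskip\noindent\emph{Step $0$ uses only $H_1$.}
Call a pair \emph{irregular} if it lies in $\partial\cP$ or its degree in $H_1$ is not $d\pm d^{2/3}$. By (H4) and Lemma~\ref{l:place}, every pair is adjacent to $O(d^{2/3})$ irregular pairs. Give weight $2/d$ to each triple of $H_1$ with no irregular pair. Next, let $f$ be an irregular pair with $h\in\{1,2\}$ copies in $G_0$. At least $(\gamma/2)\log n$ triples of $H_1$ have $f$ as their only irregular pair, and we share total weight $h$ equally among them. Finally, share the weight of each triple equally among the triangles of $G_0$ on it.

These triangles are free, since each contains at most one pair of $\partial\cP$. Their weights are $O(1/\log n)$. Every copy lies in $O(\log n)$ of them and has total weight $1\pm O(d^{-1/3})$. As $r_0$ is polynomial in $\log\log n$, Lemma~\ref{l:step} applies.

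\smallskip\noindent\emph{Steps $1\le i<I$.}
Take the weights $x_t$ of Lemma~\ref{l:frac}, and put $D_i=r_i^{3K}\log^2n$. Retain each triangle independently with probability $D_ix_t$, and give the retained triangles weight $1/D_i$. With probability $1-O(n^{-3})$, every copy lies in $(1\pm r_i^{-K})D_i\le e^{r_i}$ retained triangles, and Lemma~\ref{l:step} applies. Otherwise we fail. Including this sampling, the bound in Lemma~\ref{l:step}(i) holds with $x_t$ replaced by $2/(\rho_i^2n)$.

\smallskip\noindent\emph{The last step.}
Every vertex lies in at most $2\sigma^5n$ copies of $G_I$. For each of these copies $xy$ in turn, add a triple $xyw$. Here $w$ is uniform among the vertices such that $xw$ and $yw$ are edges of $X$ not yet used in this step, and $w$ has been chosen fewer than $\sigma^{5/2}n$ times. Only $O(\sigma^{5/2}n)$ common $X$-neighbours of $x$ and $y$ are excluded, so there are at least $\sigma^2n/3$ choices.

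Let $\cM$ consist of all triples added, and let $L$ be the set of unused edges of $X$. The degree condition of Lemma~\ref{l:temp}(ii) holds. The system was acyclic before the last step, and each triple of that step has an edge of $X$ at each of its vertices. So the condition on cycles holds too.

It remains to bound the probability that $S\subset\cM$. For each triple of $S$, specify the step at which it is added. If this is a step $1\le i<I$, also specify its three copies. If it is the last step, specify its copy in $G_I$. The specified copies must be distinct. Apply Lemma~\ref{l:step}(i) at each step in turn, with $F$ the set of copies specified for later steps. A copy that must survive until $G_i$ contributes a factor $\prod_{h<i}(1+r_h^{-2})/r_h\le\rho_i$. Summing over the specifications, each triple of $S$ contributes at most
\[
\sum_{i=1}^{I-1}8\rho_i^3\cdot\frac{2r_i^K}{\rho_i^2n}+6\rho_I\cdot\frac3{\sigma^2n},
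\]
which is $o(1/n)$ by \eqref{e:sums}.
\end{proof}

\section{Hitting time, threshold and enumeration}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Run the procedures of Lemmas~\ref{l:place} and~\ref{l:cover}, and condition on their success, which has probability at least $1/2$. By Lemma~\ref{l:temp}(ii), there is $\cF^*\subset\cF$ such that
\[
\cP_2+\textstyle\sum_{T\in\cF}\cB_0(T)+\cM+\cF^*
\]
is a neighbourly surface. Put $s_T=\one[T\in\cF^*]$. For each $T\in\cF^*$, replace $\cB_0(T)+T$ by the equivalent system $\cB_1(T)$ of Lemma~\ref{l:equiv}. We obtain the neighbourly surface
\[
\mathcal S=\cP_2+\textstyle\sum_{T\in\cF}\cB_{s_T}(T)+\cM .
\]

Let $\Omega$ be the disjoint union of the set of candidates and the set of triples. Let $\mathbf S\subset\Omega$ consist of the candidates $(T,s_T,j_T,\phi_T)$ for $T\in\cF$, and the triples of $\cM\setminus H_1$. Then $|\mathbf S|\le n^2$. To bound the probability that $\mathbf S$ contains given candidates and triples, we ignore the states $s_T$ and apply first Lemma~\ref{l:place} and then Lemma~\ref{l:cover}. Allowing a factor two for the conditioning, the hypothesis of Lemma~\ref{l:spread} holds with
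\[
\kappa(B)=4\theta(B)/J\quad\text{for candidates},\qquad\kappa(t)=2\varepsilon/n\quad\text{for triples}.
\]

As classes take the slots and the individual triples. Draw candidates as in Lemma~\ref{l:dom}, and independently draw the triples of $H_4$. By the choice of $J$ we have $\theta(B)/4\ge K_0\kappa(B)\log n$. Also $p\ge K_0\kappa(t)\log n$, because $\varepsilon=o(1)$. So whp the drawn elements contain a possible value of $\mathbf S$. Whp, moreover, all drawn candidates are contained in $H_3$. The triples of a booster that are not fresh lie in $H_1$. Hence the surface $\mathcal S$ belonging to this value of $\mathbf S$ satisfies \eqref{e:goal}, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:law}]
Couple $\cH^3(n,p)$ with the process by means of the weights. By Theorem~\ref{t:main}, the probability in question is within $o(1)$ of the probability that every pair has degree at least two. Suppose that $c_n\to c$. By the Poisson approximation of Cooley, Kang and Koch \cite{CKK,CKK2}, whp no pair has degree zero, and the number of pairs of degree one converges in distribution to a Poisson variable with mean $e^{-c}$. This gives the limit $e^{-e^{-c}}$. The other two cases follow by monotonicity.
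\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:count}]
Put $m=n(n-1)/3$. There are at most $\binom{\binom n3}{m}\le(en/2)^m$ neighbourly surfaces on $[n]$. Let $N$ be the number of non-orientable ones. By Theorem~\ref{t:main} and (H1), whp $\cH^3(n,3\log n/n)$ contains one of them. The union bound therefore gives
\[
N\,(3\log n/n)^m\ge1-o(1).
\]
So both numbers are $n^{(1/3+o(1))n^2}$. Passing to isomorphism classes changes them by a factor of at most $n!$.
\end{proof}

\end{document}
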